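\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\let\hat\widehat
\let\phi\varphi
\let\epsilon\varepsilon

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Gal}{\mathrm{Gal}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}


\title{Horseshoes and multipliers of non-archimedean rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

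\begin{abstract}
Let $K$ be a complete algebraically closed non-archimedean field of characteristic $0$, of any residue characteristic. What do the multipliers along a single horseshoe remember about a rational map over $K$? We show that they determine it up to an algebraic correspondence: a conjugacy between horseshoes that preserves multipliers is analytic, and an analytic conjugacy along a homoclinic orbit is algebraic. These are the non-archimedean counterparts of theorems of Sullivan, Inou and Ji--Xie, and they hold with no exceptional maps. We prove more generally that pairwise distinct marked multiplier spectra are algebraically independent, and we determine the maps whose repelling multipliers lie in a given closed subfield.
\end{abstract}

\subjclass[2020]{37P20; 37P05; 37P40; 11S82; 30G06}

\keywords{Non-archimedean dynamical system; multiplier spectrum; horseshoe; Poincaré function; semi-conjugacy; $p$-adic meromorphic function}

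\maketitle

\tableofcontents

\section*{Introduction}

Let $K$ be an algebraically closed field of characteristic $0$, complete for a nontrivial non-archimedean absolute value, for instance $K=\Cp$, and let $f \in K(z)$ be a rational map of degree at least $2$, with iterates $f^n$. By a disc we mean the image of the closed unit disc under a Möbius transformation. A \emph{horseshoe} for $f$ with $m \geq 2$ branches is a disc $D$ together with disjoint discs $D_0,\dots,D_{m-1} \subset D$, each of which is mapped bijectively onto $D$ by $f$. For example, the unit disc carries a horseshoe for $\lambda z(1-z)$ when $|\lambda|>1$. Some iterate of $f$ has a horseshoe as soon as $f$ has a repelling periodic point (see lemma \ref{existence}).

For every $\omega \in \{0,\dots,m-1\}^{\N}$, there is exactly one point $x_f(\omega)$ whose $n$-th iterate lies in $D_{\omega_n}$ for all $n$. If $\omega$ has exact period $n$, we let $\mu_f(\omega)=(f^n)'(x_f(\omega))$, and we call the function $\mu_f$ the \emph{marked multiplier spectrum} of the horseshoe.

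\begin{question}
\label{question}
If two rational maps over $K$ have horseshoes with the same marked multiplier spectrum, are they related by an algebraic correspondence?
\end{question}

A horseshoe contains only $m^n$ of the $(\deg f)^n+1$ fixed points of $f^n$, so it is not even clear that the two maps have the same degree.

Over $\C$, the answer is known. Sullivan \cite{Sul} showed that a conjugacy between nonlinear conformal repellers which preserves the moduli of the multipliers is conformal or anticonformal. Buff and Epstein \cite{BE} and Inou \cite{Inou} showed how to extend local holomorphic conjugacies, and Ji and Xie \cite{JX23,JX} answered question \ref{question} positively, away from the exceptional maps. The passage from analytic to algebraic \cite[\S 2]{JX} rests on the uniformization of Riemann surfaces and on a theorem of Eremenko \cite{Ere} about transcendental semi-conjugacies. It cannot be carried over to $K$ by an isomorphism of fields, since a horseshoe is not an algebraic object. In the non-archimedean setting, Gong and Yap \cite{GY} and Ji and Yap \cite{JY} recently obtained rigidity theorems in residue characteristic $0$, under hypotheses on Julia sets or on equilibrium measures. As far as we know, question \ref{question} was open over every $K$.

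We answer it completely.

\begin{theo}
\label{main theo}
Let $f,g \in K(z)$ have horseshoes with the same number of branches, and let $\sigma$ be the map $x_f(\omega) \mapsto x_g(\omega)$. The following are equivalent:
\begin{enumerate}
\item $\mu_f=\mu_g$;
\item there is a nonzero $P \in K[X,Y]$ such that $P(\mu_f(\omega),\mu_g(\omega))=0$ for all periodic $\omega$;
\item near some point, $\sigma$ is the restriction of an analytic function;
\item the graph of $\sigma$ is contained in an algebraic curve of $\PP \times \PP$.
\end{enumerate}
If they hold, there are nonconstant $h,U,V \in K(z)$ such that $f \circ U=U \circ h$ and $g \circ V=V \circ h$, and the graph of $\sigma$ lies in the image of $(U,V)$. In particular, $\deg f=\deg g$.
\end{theo}

The main step is a non-archimedean version of Inou's theorem. A \emph{homoclinic orbit} of a repelling fixed point $x$ is a sequence $(x_n)_{n \geq 0}$ such that $x_0=x$, $x_1 \neq x$, $f(x_{n+1})=x_n$ and $x_n \to x$.

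\begin{theo}
\label{theo inou}
Let $f,g \in K(z)$, and let $\mathcal{U} \subset \PP(K)$ be an open set containing a repelling fixed point $x$ of $f$ and a homoclinic orbit of $x$. Let $\sigma : \mathcal{U} \to \PP(K)$ be locally analytic, nonconstant near $x$, and such that $\sigma \circ f=g \circ \sigma$ on $\mathcal{U} \cap f^{-1}(\mathcal{U})$. Then the graph of $\sigma$ near $x$ lies in an irreducible algebraic curve which is invariant under $(f,g)$.
\end{theo}

The implication $(2) \Rightarrow (1)$ of theorem \ref{main theo} holds for any number of maps. As for the invariant varieties of Medvedev and Scanlon \cite{MS}, all relations come from pairs.

\begin{theo}
\label{theo independence}
Let $f_1,\dots,f_k \in K(z)$ have horseshoes with the same number of branches. If the functions $\mu_{f_1},\dots,\mu_{f_k}$ are pairwise distinct, then the points $(\mu_{f_1}(\omega),\dots,\mu_{f_k}(\omega))$, for $\omega$ periodic, are Zariski dense in $K^k$.
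\end{theo}

We deduce from this a $p$-adic form of Sullivan's theorem, in which the modulus is replaced by the norm down to $\Qp$, and complex conjugation by $\Gal(\Qpbar/\Qp)$ (corollary \ref{norms}).

Finally, Eremenko and van Strien \cite{EvS} proved that a complex rational map with real repelling multipliers is a Lattès map or has its Julia set in a circle. We prove the following analogue, where the Julia set is taken in $\PP(K)$.

\begin{theo}
\label{theo subfield}
Let $L$ be a closed subfield of $K$, and let $f \in K(z)$ have degree at least $2$ and a repelling periodic point. The multipliers of all the repelling cycles of $f$ belong to $L$ if and only if, after conjugation by a Möbius transformation, $f$ belongs to $L(z)$ and its Julia set is contained in $\PP(L)$.
\end{theo}

To prove theorem \ref{theo inou}, we linearize $f$ at $x$, which turns the conjugacy into a pair of meromorphic functions on $K$. The homoclinic orbit forces them to have a nontrivial common right factor (\S\ref{sec factors}). If they are algebraically independent, this factor produces a transcendental semi-conjugacy from a polynomial with a repelling fixed point to a rational map (\S\ref{sec poincare}), and a count of ramification shows that there is no such thing (\S\ref{sec semiconj}). Multipliers are treated in \S\ref{sec horseshoes} and \S\ref{sec fields}.

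\section{Entire and meromorphic functions}
\label{sec functions}

In this section, we collect the facts about analytic functions that we need. All radii are taken in $|K^\times|$, and we write $\Delta_r=\{z \in K : |z| \leq r\}$. Every disc is uncountable. If $F=\sum c_nz^n$ is entire, let $|F|_r=\max |c_n|r^n$. This norm is multiplicative, and $|F'|_r \leq |F|_r/r$.

By the theory of Newton polygons, a nonzero entire function has finitely many zeros in each $\Delta_r$, and it is equal to $cz^j\prod(1-z/a)$, where $a$ runs through its nonzero zeros with multiplicities. Conversely, such a product converges as soon as each $\Delta_r$ contains finitely many of the $a$. Thus an entire function is determined by its zeros up to a constant, it is a polynomial if it has finitely many zeros, and divisibility can be read on the zeros. If $G$ divides $F \neq 0$, then $|G|_r=O(|F|_r)$ as $r \to \infty$.

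Let $\M$ be the field of quotients of entire functions. A function which is a quotient of analytic functions on each $\Delta_r$ belongs to $\M$. If $s \in \M$ is nonconstant, we write $s=s_0/s_\infty$ with $s_0,s_\infty$ entire without common zeros, and we let $s_a=s_0-as_\infty$ for $a \in K$. The zeros of $s_a$ form the fiber $s^{-1}(a)$, for every $a \in \PP(K)$. In particular, $s$ omits at most one value. We write $e_s(z)$ for the local degree of $s$ at $z$, and we say that $z$ is \emph{simple} if $e_s(z)=1$, and \emph{multiple} otherwise. The multiple points are the zeros of the nonzero entire function $W=s_0's_\infty-s_0s_\infty'$.

\begin{lemm}
\label{valence}
Let $s \in \M$ be nonconstant.
\begin{enumerate}
\item For each $r$, the cardinal of $s^{-1}(a) \cap \Delta_r$ is bounded independently of $a$.
\item If $s(K)=\PP(K)$, then $s(\Delta_r)=\PP(K)$ for some $r$.
\end{enumerate}
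\end{lemm}
\begin{proof}
For $(a,b) \in K^2$ with $\max(|a|,|b|)=1$, write $as_0+bs_\infty=\sum c_nz^n$. All norms on $K^2$ are equivalent, so that $|as_0+bs_\infty|_r \geq \delta$ for some $\delta>0$ independent of $(a,b)$. There is $N$ such that $|c_n|r^n<\delta$ for all $n>N$ and all $(a,b)$, and then $as_0+bs_\infty$ has at most $N$ zeros in $\Delta_r$.

If $s$ is surjective, no $as_0+bs_\infty$ is constant, so the linear map $(a,b) \mapsto (c_1,\dots,c_N)$ is injective for $N$ large. Hence $\max_{1 \leq n \leq N}|c_n|$ is bounded below, while $|c_0|$ is bounded above. For $r$ large and independent of $(a,b)$, we get $\max_{n \geq 1}|c_n|r^n>|c_0|$, and there is a zero in $\Delta_r$.
\end{proof}

The next lemma is a weak form of Nevanlinna's theorem on totally ramified values.

\begin{lemm}
\label{five}
If $s \in \M$ is not rational, there are at most five $a \in \PP(K)$ such that all but finitely many points of $s^{-1}(a)$ are multiple.
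\end{lemm}
\begin{proof}
Suppose that $a_1,\dots,a_6$ are such values, and let $\|s\|_r=\max(|s_0|_r,|s_\infty|_r)$. Any two of the $s_{a_i}$ span the same space as $s_0$ and $s_\infty$, so there is $c>0$ such that for each $r$, five of the $|s_{a_i}|_r$ are at least $c\|s\|_r$. Thus $\|s\|_r^5=O(\prod_i|s_{a_i}|_r)$. At a zero of $s_{a_i}$ of order $j \geq 2$, the function $W$ vanishes to order $j-1 \geq j/2$. Hence $\prod_i s_{a_i}$ divides $QW^2$ for some nonzero polynomial $Q$, and $\|s\|_r^5=O(r^{\deg Q}\|s\|_r^4)$. This forces $s_0$ and $s_\infty$ to be polynomials.
\end{proof}

\begin{lemm}
\label{descent}
Let $\pi$ be a nonconstant entire function.
\begin{enumerate}
\item If $s \in \M$ is constant on $\pi^{-1}(v)$ for all but countably many $v \in K$, then $s=\hat{s} \circ \pi$ with $\hat{s} \in \M$, and $\hat{s}$ is entire if $s$ is.
\item If $\pi$ is a polynomial, then $\M$ has degree $\deg \pi$ over its subfield $\{F \circ \pi : F \in \M\}$.
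\end{enumerate}
\end{lemm}
\begin{proof}
For $r$ large, $\pi$ maps $\Delta_r$ onto $\Delta_R$, where $R=|\pi|_r$, with some degree $N \geq 1$. By Weierstrass division, every analytic function on $\Delta_r$ can be written in a unique way as $\sum_{i<N}z^iF_i(\pi(z))$, with $F_i$ analytic on $\Delta_R$. If $\pi$ is a polynomial, then $N=\deg \pi$ for $r$ large, and by uniqueness the $F_i$ attached to an entire function are entire. This proves (2).

For (1), choose a nonzero polynomial $Q$ such that $Q(\pi)s$ has no pole in $\Delta_r$, and expand $Q(\pi)s$ as above. For all but countably many $v \in \Delta_R$, the polynomial $\sum_{i<N}F_i(v)z^i$ takes the same value at $N$ distinct points. Hence $F_i=0$ for $i \geq 1$, and $s=(F_0/Q) \circ \pi$ on $\Delta_r$. The functions $F_0/Q$ are compatible as $r$ grows, and they define $\hat{s}$. It has no pole if $s$ has none, because $\pi(K)=K$.
\end{proof}

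\begin{theo}
\label{picard}
Every subfield of $\M$ which is finitely generated of transcendence degree $1$ over $K$ is of the form $K(s)$.
\end{theo}
\begin{proof}
Such a field is the function field of a smooth projective curve which receives a nonconstant analytic map from the affine line. By \cite[Thm. 4.5.1]{Berk}, every analytic map from the affine line to a smooth projective curve of positive genus is constant.
\end{proof}

\section{Common right factors}
\label{sec factors}

In this section, we construct the greatest common right factor, for composition, of two meromorphic functions. For complex entire functions, this was done by Eremenko and Rubel \cite{ER} by forming a quotient of $\C$. Here we use instead that entire functions are determined by their zeros. We start with a form of Cherry's theorem \cite{Cherry} on greatest common divisors.

\begin{lemm}
\label{gcd}
If $A$ and $B$ are nonzero entire functions of two variables, there are entire functions $E,A_1,B_1$ such that $A=EA_1$, $B=EB_1$, and $A_1,B_1$ have at most countably many common zeros.
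\end{lemm}
\begin{proof}
Choose radii $r_n$ increasing to infinity, and let $T_n$ be the Tate algebra of $\Delta_{r_n}^2$. It is a factorial ring of dimension $2$ (see \cite[\S 5.2]{BGR}), in which two nonzero elements are coprime if and only if they have finitely many common zeros. Let $G_n$ be a greatest common divisor of $A$ and $B$ in $T_n$. Then $A/G_{n+1}$ and $B/G_{n+1}$ remain coprime in $T_n$, so that $G_{n+1}=u_nG_n$ with $u_n \in T_n^\times$. We scale the $G_n$ so that $u_n(0)=1$. Then $u_n-1$ has norm less than $1$ in $T_n$, and hence less than $r_j/r_n$ in $T_j$ for $j \leq n$. The $G_n$ therefore converge to an entire function $E$ such that $E/G_j \in T_j^\times$ for all $j$, and $E$ has the required property.
\end{proof}

Let $\Psi,\Phi \in \M$ be nonconstant. The \emph{class} of $z \in K$ is the set
$$C(z)=\{w \in K : \Psi(w)=\Psi(z) \textrm{ and } \Phi(w)=\Phi(z)\}.$$

\begin{prop}
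\label{factor}
There exist a nonconstant $\pi \in \M$ and a countable set $Z \subset K$ such that $C(z)=\pi^{-1}(\pi(z))$ for all $z \notin Z$, and such that one of the following holds:
\begin{enumerate}
\item $\Psi$ and $\Phi$ belong to $K(\pi)$;
\item $\pi$ is entire, and $\Psi=\hat{\Psi} \circ \pi$ and $\Phi=\hat{\Phi} \circ \pi$ with $\hat{\Psi},\hat{\Phi} \in \M$.
\end{enumerate}
\end{prop}
\begin{proof}
We apply lemma \ref{gcd} to
$$A(z,w)=\Psi_0(z)\Psi_\infty(w)-\Psi_\infty(z)\Psi_0(w), \quad B(z,w)=\Phi_0(z)\Phi_\infty(w)-\Phi_\infty(z)\Phi_0(w).$$
Let $Z$ be a countable set which contains both coordinates of each common zero of $A_1$ and $B_1$ and all the multiple points of $\Psi$ and $\Phi$, and which is both a union of fibers of $\Psi$ and a union of fibers of $\Phi$. For $z \notin Z$, the zeros of $E(z,\cdot)$ are the points of $C(z)$, and they are simple since $E(z,\cdot)$ divides $A(z,\cdot)$. The same holds for $E(\cdot,z)$. In particular,
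\begin{equation}
\label{proportional}
E(z',\cdot) \in K^\times \cdot E(z,\cdot) \quad \textrm{if } z \notin Z \textrm{ and } z' \in C(z).
\end{equation}

Let $w_1,w_2,w_3 \notin Z$ be in distinct classes, and let $E_i=E(\cdot,w_i)$. These three functions are nonconstant, and no two of them have a common zero. We claim that $E_3$ is a linear combination of $E_1$ and $E_2$. Let $a=E_2(w_3)$ and $b=-E_1(w_3)$, which are nonzero. By \eqref{proportional}, $aE_1+bE_2$ vanishes on $C(w_3)$, so that
$$aE_1+bE_2=QE_3$$
for some nonzero entire function $Q$. In the same way, $a'E_2+b'E_3=Q_1E_1$ with $a',b' \in K^\times$ and $Q_1$ entire. Eliminating $E_3$ gives $(a'Q+bb')E_2=(QQ_1-ab')E_1$, so $E_1$ divides $a'Q+bb'$. If $Q$ is not constant, this shows that $|E_1|_r=O(|Q|_r)$, and by symmetry $|E_2|_r=O(|Q|_r)$. Then $|Q|_r|E_3|_r=O(|Q|_r)$ and $E_3$ is constant, which is false. So $Q$ is constant, as claimed.

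We now fix $w_1,w_2$ and let $\pi=E_1/E_2$. By the claim, $E(\cdot,z)$ is a linear form in $E_1$ and $E_2$ for every $z \notin Z$, so that $C(z)=\pi^{-1}(\pi(z))$.

If $\pi$ omits a value, we compose it with a Möbius transformation to make it entire, and (2) follows from lemma \ref{descent}. Otherwise, by lemma \ref{valence}, some $\Delta_r$ meets every fiber of $\pi$. For $\alpha \in \Psi(K \setminus Z)$, the fiber $\Psi^{-1}(\alpha)$ is then the union of a finite number $N(\alpha)$ of classes. Comparing zeros, we see that $\Psi_\alpha$ is a product of $N(\alpha)$ linear forms in $E_1$ and $E_2$. Since $\Psi(K \setminus Z)$ is uncountable, there are $\alpha \neq \beta$ with $N(\alpha)=N(\beta)$. Then $\Psi_\alpha/\Psi_\beta \in K(\pi)$, and so $\Psi \in K(\pi)$. The same argument applies to $\Phi$, and (1) holds.
\end{proof}

\section{Semi-conjugates of polynomials}
\label{sec semiconj}

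In this section, we prove the result that takes the place of Eremenko's theorem. Let $h$ be a polynomial of degree $d \geq 2$, let $f \in K(z)$, and let $\Theta \in \M$ satisfy $\Theta \circ h=f \circ \Theta$. We compare $h^n$ with a rational map, and we count ramification as in the orbifold arguments of Pakovich \cite{Pak} for rational semi-conjugacies. A point of $h^{-n}(w)$ is called simple or multiple with respect to $h^n$.

\begin{prop}
\label{alternative}
Assume that $\Theta$ is not rational. For each $w \in K$ there is a constant $C$ such that, for every $n \geq 1$, the set $h^{-n}(w)$ has at most $5C$ simple points or at most $C$ multiple points.
\end{prop}
\begin{proof}
Since $|h(z)|>|z|$ for $|z|$ large, all the sets $h^{-n}(w)$ lie in one disc $\Delta_r$. By lemma \ref{valence}, we can choose $C$ such that in $\Delta_r$, the function $\Theta$ takes each value at most $C$ times and has at most $C$ multiple points.

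Fix $n$, and let $\M_n=\{F \circ h^n : F \in \M\}$, a field isomorphic to $\M$. The function $\Theta$ is a solution of $f^n(X)=\Theta \circ h^n$, so the coefficients of its minimal polynomial over $\M_n$ are algebraic over $K(\Theta \circ h^n)$. By theorem \ref{picard}, these coefficients and $\Theta \circ h^n$ generate a field $K(t \circ h^n)$ with $t \in \M$, and $K(t \circ h^n,\Theta)=K(s)$ with $s \in \M$. There are thus $H,V \in K(z)$ such that
$$t \circ h^n=H \circ s, \qquad \Theta=V \circ s.$$
In particular $s$ is not rational. By construction, $\Theta$ has the same degree over $K(t \circ h^n)$ as over $\M_n$. Hence $s$ has degree $\deg H$ over $\M_n$, and the equation $H(X)=t \circ h^n$ is irreducible over $\M_n$.

Let $\Omega$ be the field of formal Puiseux series over $K$ in a variable $\xi$. Given $v \in K$, we embed $\M_n$ in $\Omega$ by $F \circ h^n \mapsto F(v+\xi)$. By lemma \ref{descent}, this embedding has $d^n$ extensions to $\M$. They are therefore the maps $F \mapsto F(\zeta)$, where $\zeta \in \Omega$ runs through the solutions of $h^n(\zeta)=v+\xi$. By irreducibility,
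\begin{equation}
\label{roots}
\{X \in \Omega : H(X)=t(v+\xi)\}=\{s(\zeta) : h^n(\zeta)=v+\xi\}.
\end{equation}
For $y \in \PP(K)$, let $\nu(y)$ be the least common multiple of the $e_H(y')$ for $y' \in H^{-1}(y)$. In suitable formal coordinates at $y'$ and $y$, the map $H$ is $X \mapsto X^{e_H(y')}$. Hence the set \eqref{roots} is contained in $K(\!(\xi)\!)$ if and only if $\nu(t(v))$ divides $e_t(v)$. Note also that
\begin{equation}
\label{degrees}
e_H(s(z)) \cdot e_s(z)=e_t(v) \quad \textrm{if $z$ is a simple point of } h^{-n}(v).
\end{equation}

Let us say that $y' \in \PP(K)$ is \emph{special} if $e_H(y')<\nu(H(y'))$. If $v$ is not a critical value of $h^n$, all the $\zeta$ are power series in $\xi$, so that $\nu(t(v))$ divides $e_t(v)$. By \eqref{degrees}, every $z \in h^{-n}(v)$ such that $s(z)$ is special then satisfies $e_s(z) \geq 2$. Only finitely many $z$ lie above the critical values of $h^n$, so lemma \ref{five} shows that there are at most five special points.

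We now take $v=w$. Suppose that $\nu(t(w))$ does not divide $e_t(w)$. If $z$ is a simple point of $h^{-n}(w)$, then $s(z)$ is special by \eqref{degrees}. This leaves at most five possible values for $\Theta(z)=V(s(z))$, so there are at most $5C$ simple points.

Suppose that $\nu(t(w))$ divides $e_t(w)$. Then $\Theta(\zeta)=V(s(\zeta))$ belongs to $K(\!(\xi)\!)$ for every $\zeta$. Let $z \in h^{-n}(w)$, let $e=e_{h^n}(z)$, and choose $\zeta$ with constant term $z$. The order of $\zeta-z$ in $\xi$ is $1/e$, so $e_\Theta(z)/e$ is an integer. The multiple points of $h^{-n}(w)$ are therefore multiple points of $\Theta$, and there are at most $C$ of them.
\end{proof}

\begin{theo}
\label{theo semiconj}
If $h$ has a repelling fixed point, then $\Theta$ is rational.
\end{theo}
\begin{proof}
The multipliers of $z^d$ at its fixed points are $0$ and $d$, and $|d| \leq 1$, so $h$ is not conjugate to $z^d$. It follows that $\# h^{-n}(c) \to \infty$ for every $c \in K$. Indeed, if $h^{-2}(c)$ were a single point, then $h$ would have a single critical point and would fix it; and if $X$ is a finite set with at least two elements, then $\# h^{-1}(X) \geq d\cdot\# X-(d-1)>\# X$.

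Assume that $\Theta$ is not rational, and let $\mathcal{P}=\{h^j(c) : j \geq 1,\ h'(c)=0\}$. If $w=h^j(c)$ belongs to $\mathcal{P}$, the points of $h^{-(n-j)}(c)$ are multiple points of $h^{-n}(w)$, and their number tends to infinity. By proposition \ref{alternative}, the number of simple points of $h^{-n}(w)$ is bounded, and so $\# h^{-n}(w) \leq d^n/2+O(1)$. Since
$$\sum_{w \in K}(d^n-\# h^{-n}(w))=d^n-1,$$
the set $\mathcal{P}$ has at most two elements. If it had only one, that point would be fixed and would have a single preimage, and $h$ would be conjugate to $z^d$. Thus $\mathcal{P}=\{a,b\}$ with $a \neq b$.

If $z \notin \mathcal{P}$ were a simple zero of $h-a$, then $h^{-(n-1)}(z)$ would consist of $d^{n-1}$ simple points of $h^{-n}(a)$. The same goes for $b$. So the polynomial $(h-a)(h-b)$ has no simple zero outside $\{a,b\}$. It has degree $2d$ and exactly $d+1$ distinct zeros. Hence $a$ and $b$ are simple zeros and the $d-1$ others are double, which gives
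$$d^2(h-a)(h-b)=(z-a)(z-b)(h')^2.$$
At a fixed point outside $\{a,b\}$, we get $h'=\pm d$. At a fixed point in $\{a,b\}$, differentiating gives $h'=d^2$. No fixed point of $h$ is repelling, which is a contradiction.
\end{proof}

\begin{rema}
The hypothesis on $h$ is needed. The $x$-coordinate on a Tate curve $K^\times/q^{\Z}$ is a transcendental meromorphic function of $z+z^{-1}$, and it semi-conjugates the Chebyshev polynomials to Lattès maps.
\end{rema}

\section{From Poincaré functions to algebraic curves}
\label{sec poincare}

In this section, we prove theorem \ref{theo inou}. We first recall how to linearize $f$ at a repelling fixed point $x$, with multiplier $\lambda$. Let $D_0 \subset D$ be discs containing $x$ such that $f : D_0 \to D$ is bijective, and choose a coordinate in which $x=0$ and $D=\Delta_1$. The inverse of this bijection is $\phi(z)=\lambda^{-1}z(1+\epsilon(z))$, with $\epsilon(0)=0$ and $|\epsilon|_1<1$. Its logarithm in the sense of Lubin \cite{Lub},
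$$\ell(z)=\lim_{n \to \infty}\lambda^n\phi^n(z)=z\prod_{n \geq 0}\bigl(1+\epsilon(\phi^n(z))\bigr),$$
is an analytic automorphism of $\Delta_1$ such that $\ell \circ \phi=\lambda^{-1}\ell$. The formula $\Psi(z)=f^n(\ell^{-1}(\lambda^{-n}z))$, for $n$ large, extends $\ell^{-1}$ to an element of $\M$. This is the \emph{Poincaré function} of $f$ at $x$. It maps $\Delta_1$ isomorphically onto $D$, and it satisfies $\Psi(0)=x$ and $\Psi(\lambda z)=f(\Psi(z))$.

\begin{theo}
\label{theo poincare}
Let $f,g \in K(z)$, let $|\lambda|>1$, and let $\Psi,\Phi \in \M$ be nonconstant, with $e_\Psi(0)=1$ and
$$\Psi(\lambda z)=f(\Psi(z)), \qquad \Phi(\lambda z)=g(\Phi(z)).$$
Assume that $C(z) \neq \{z\}$ for uncountably many $z$. Then there exist $\pi \in \M$ and nonconstant $h,U,V \in K(z)$ such that $\Psi=U \circ \pi$, $\Phi=V \circ \pi$, $f \circ U=U \circ h$ and $g \circ V=V \circ h$.
\end{theo}
\begin{proof}
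It is enough to show that $K(\Psi,\Phi)$ has transcendence degree $1$. Indeed, this field is then of the form $K(\pi)$ by theorem \ref{picard}. It is stable under $z \mapsto \lambda z$, so $\pi(\lambda z)=h(\pi(z))$ with $h$ rational, and the relations follow.

We may therefore assume that we are in case (2) of proposition \ref{factor}, whose notation we use, and that $\pi(0)=0$. If $z' \in C(z)$, then $\lambda z' \in C(\lambda z)$. The function $\pi(\lambda z)$ is thus constant on $\pi^{-1}(v)$ for $v \notin \pi(Z \cup \lambda^{-1}Z)$. By lemma \ref{descent}, we have $\pi(\lambda z)=h(\pi(z))$ with $h$ entire, and then
$$\hat{\Psi} \circ h=f \circ \hat{\Psi}, \qquad \hat{\Phi} \circ h=g \circ \hat{\Phi}.$$
The map $(\hat{\Psi},\hat{\Phi})$ is injective on $K \setminus \pi(Z)$. If $v \notin h(\pi(Z))$, it therefore embeds $h^{-1}(v)$ in the finite set $f^{-1}(\hat{\Psi}(v)) \times g^{-1}(\hat{\Phi}(v))$. Hence $h$ is a polynomial.

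Since $e_\Psi(0)=1$, we have $\pi'(0) \neq 0$, so that $h(0)=0$ and $h'(0)=\lambda$. If $h$ had degree $1$, then $\pi$ would be linear and we would have $C(z)=\{z\}$ for all $z \notin Z$, contrary to our assumption. So $\deg h \geq 2$, and theorem \ref{theo semiconj} shows that $\hat{\Psi}$ and $\hat{\Phi}$ are rational. Thus $\Psi,\Phi \in K(\pi)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo inou}]
Let $\Psi$ be the Poincaré function of $f$ at $x$. On a small disc $\Delta_r$, the function $\Phi=\sigma \circ \Psi$ is analytic and nonconstant, and $\Phi(z)=g(\Phi(\lambda^{-1}z))$. This equation extends it to an element of $\M$.

For $n$ large, we have $x_n=\Psi(z_n)$ with $z_n \in \Delta_r$ nonzero. If $z$ is close to $z_n$, then $\Psi(z)$ and its first $n$ iterates lie in $\mathcal{U}$, so that
$$\Phi(\lambda^nz)=g^n(\sigma(\Psi(z)))=\sigma(f^n(\Psi(z)))=\sigma(\Psi(\lambda^nz)).$$
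Moreover, $\Psi(\lambda^nz)$ is close to $x$, so it is equal to $\Psi(z')$ for some $z'$ close to $0$. Then $z' \in C(\lambda^nz)$ and $z' \neq \lambda^nz$. Theorem \ref{theo poincare} applies, and the image of $(U,V)$ is the required curve.
\end{proof}

In particular, we obtain the statement that Inou proved over $\C$ for polynomial-like restrictions.

\begin{coro}
Let $D' \subset D$ be discs such that $f$ maps $D'$ onto $D$ with degree at least $2$, and assume that $D'$ contains a repelling fixed point $x$. If $\sigma$ is a nonconstant analytic function on $D$ such that $\sigma \circ f=g \circ \sigma$ on $D'$ for some $g \in K(z)$, then $\sigma$ is algebraic.
\end{coro}
\begin{proof}
The point $x$ has a preimage $x_1 \neq x$ in $D'$. The map $f$ multiplies the radius of a subdisc of $D'$ containing $x$ by at least $|f'(x)|$, so the successive images of a small disc around $x$ stay in $D'$ until one of them contains $D'$. Hence $x_1$ belongs to a homoclinic orbit contained in $D'$. By theorem \ref{theo inou}, $\sigma$ satisfies an algebraic equation near $x$, and therefore on $D$.
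\end{proof}

\section{Horseshoes and their multipliers}
\label{sec horseshoes}

In this section, we prove theorems \ref{main theo} and \ref{theo independence}. As Ji and Xie do in \cite{JX23}, we extract information from the cycles which spend a long time near a fixed point.

Consider a horseshoe $(D;D_0,\dots,D_{m-1})$ for $f$. Let $\lambda$ be the multiplier of the fixed point in $D_0$, and let $\Psi$ be its Poincaré function. We identify $D$ with $\Delta_1$ by means of $\Psi$, and we write $t$ for this coordinate. The inverse of $f : D_j \to D$ becomes an analytic map $\phi_j : \Delta_1 \to \Delta_1$, which multiplies all distances by a constant less than $1$, and $\phi_0(t)=\lambda^{-1}t$. For a word $u=j_1\cdots j_n$ of length $|u|=n$, let $\phi_u=\phi_{j_1} \circ \cdots \circ \phi_{j_n}$, so that
\begin{equation}
\label{deck}
\Psi(\lambda^{|u|}\phi_u(t))=\Psi(t) \quad \textrm{for } t \in \Delta_1.
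\end{equation}
Let $t(\omega)$ be the coordinate of $x_f(\omega)$. The map $\omega \mapsto t(\omega)$ is a homeomorphism onto a Cantor set $\Lambda$, and $t(u\omega)=\phi_u(t(\omega))$. The points $\phi_u(0)=t(u0^\infty)$ are dense in $\Lambda$. We say that $u$ is \emph{nontrivial} if it contains a letter other than $0$, that is if $\phi_u(0) \neq 0$.

For a nonempty word $u$, let $\mu(u)=1/\phi_u'(t(u^\infty))$ and $\delta(u)=1/\phi_u'(0)$. Then $\mu(u)$ is a power of $\mu_f(u^\infty)$, and they are equal if $u$ is not a power of a shorter word. Since $\phi_{u0^n}(t)=\phi_u(\lambda^{-n}t)$, we have
\begin{equation}
\label{limit}
\lim_{n \to \infty}\lambda^{-n}\mu(u0^n)=\delta(u).
\end{equation}

The following lemma explains why there are no exceptional maps.

\begin{lemm}
\label{nonlinear}
If $u$ is nontrivial, then $\phi_u$ is not affine.
\end{lemm}
\begin{proof}
Otherwise, \eqref{deck} gives $\Psi(\alpha t+\beta)=\Psi(t)$ on $\Delta_1$, hence on $K$, with $\alpha\beta \neq 0$. Applying $f$, we get $\Psi(\alpha t+\lambda\beta)=\Psi(t)$. So $(\lambda-1)\beta$ is a period of $\Psi$, and $\Psi$ is constant on $\Z \cdot (\lambda-1)\beta$. This is impossible, because this set is infinite and bounded.
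\end{proof}

\begin{lemm}
\label{vandermonde}
Let $\rho_1,\dots,\rho_q \in K$ be distinct, with the same absolute value $r>0$. If $\sum c_i\rho_i^n=o(r^n)$ as $n \to \infty$, then all the $c_i$ are zero.
\end{lemm}
\begin{proof}
Using $q$ consecutive values of $n$ and inverting a Vandermonde matrix, we get $c_i\rho_i^n=o(r^n)$ for each $i$.
\end{proof}

Now let $f_1,\dots,f_k$ have horseshoes with $m$ branches. We add an index $i$ to the objects attached to $f_i$, and we use the notation without index for $k$-tuples, with operations taken coordinate by coordinate. Thus $\lambda=(\lambda_1,\dots,\lambda_k)$, $\phi_u(t)=(\phi_{1,u}(t_1),\dots,\phi_{k,u}(t_k))$, and $\Lambda \subset \Delta_1^k$ is the set of the points $t(\omega)=(t_1(\omega),\dots,t_k(\omega))$. For $a \in \Z^k$, we write $t^a=\prod t_i^{a_i}$. A \emph{relation} is a nonzero power series in $t_1,\dots,t_k$ which converges near $0$ and vanishes on $\Lambda$ near $0$.

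\begin{prop}
\label{linear}
If there is a relation, then there are $i \neq j$ and $c \in K^\times$ such that $t_j(\omega)=c \cdot t_i(\omega)$ for all $\omega$.
\end{prop}
\begin{proof}
By discarding some of the maps, we may assume that every relation involves all the variables. We have $k \geq 2$, because $0$ is not isolated in $\Lambda_1$. We number the maps so that $|\lambda_1|$ is minimal.

Let $F$ be a relation. For $\rho \in K^\times$, let $F_\rho$ be the sum of the terms $c_at^a$ of $F$ with $\lambda^{-a}=\rho$. Only finitely many $a \in \N^k$ have $|\lambda^{-a}|$ above a given positive bound, so $F_\rho$ is a polynomial. If $t \in \Lambda$, then $\sum_\rho \rho^nF_\rho(t)=F(\lambda^{-n}t)=0$ for $n$ large. If some $F_\rho(t)$ were nonzero, the nonzero terms with $|\rho|$ maximal would contradict lemma \ref{vandermonde}. So each $F_\rho$ vanishes on $\Lambda$.

In particular, some nonzero polynomial vanishes on $\Lambda$. Let $Q$ be one of minimal degree. Then $\partial Q/\partial t_1$ is nonzero and of smaller degree, so it is nonzero at some point $\phi_u(0)$. The series $F=Q \circ \phi_u$ is a relation in which $t_1$ has a nonzero coefficient. By the choice of $\lambda_1$, every monomial $t^a$ with $\lambda^a=\lambda_1$ has degree $1$. Hence $F_{1/\lambda_1}$ is a nonzero linear form $\sum c_it_i$ which vanishes on $\Lambda$, and all the $c_i$ are nonzero.

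It remains to show that $k=2$. The series
$$\sum_{i<k}c_i\phi_{i,1}(t_i)+c_k\phi_{k,1}\Bigl(-c_k^{-1}\sum_{i<k}c_it_i\Bigr)$$
vanishes on $\Lambda$ near $0$ and does not involve $t_k$, so it is zero. If $k \geq 3$, differentiating with respect to $t_1$ and $t_2$ gives $\phi_{k,1}''=0$, which contradicts lemma \ref{nonlinear}.
\end{proof}

\begin{prop}
\label{relation}
If a nonzero polynomial $P$ vanishes at $(\mu_{f_1}(\omega),\dots,\mu_{f_k}(\omega))$ for all periodic $\omega$, then there is a relation.
\end{prop}
\begin{proof}
Write $P=\sum c_aX^a$. Choose an exponent $a_0$ of $P$ with $|\lambda^{a_0}|$ maximal, and let $P_0$ be the sum of the terms of $P$ with $\lambda^a=\lambda^{a_0}$. If $u$ is nontrivial and $n \geq |u|$, then $u0^n$ is not a power of a shorter word. By \eqref{limit},
$$0=P(\mu(u0^n))=\sum_a c_a\delta(u)^a(\lambda^a)^n+o(|\lambda^{a_0}|^n),$$
and lemma \ref{vandermonde} gives $P_0(\delta(u))=0$.

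Let $\A$ be the finite set of the nonzero differences of two exponents of $P_0$, let $q=\#\A$ and let $N=q!$. Let $v$ be a nontrivial word. By the chain rule,
$$\mu(v)^{-n}\delta(v^n)=\prod_{i=0}^{n-1}\frac{\phi_v'(t(v^\infty))}{\phi_v'(\phi_{v^i}(0))}.$$
The factors tend to $1$, so this converges in $(K^\times)^k$. Since $P_0(\delta(v^n))=0$ for all $n$, lemma \ref{vandermonde} shows that the $\mu(v)^a$, for $a$ an exponent of $P_0$, are not pairwise distinct. Thus for every nontrivial $v$, there is $a \in \A$ such that $\mu(v)^a=1$.

We apply this to $v=u0^n$, with $u$ nontrivial. Among any $q+1$ consecutive values of $n$, two share the same $a$. So there are $a \in \A$ and $1 \leq r \leq q$ such that $\mu(u0^n)^a=\mu(u0^{n+r})^a=1$ for infinitely many $n$. By \eqref{limit}, we get first $\lambda^{ra}=1$, and then $\delta(u)^{Na}=1$.

Finally, let $u$ be any nonempty word and let $t=\phi_u(0)$. By what precedes, there are $1 \leq i<j \leq q+1$ and $a \in \A$ such that $\delta(1^iu)^{Na}=\delta(1^ju)^{Na}=1$. Since $\delta(1^iu)=\delta(u)/\phi_{1^i}'(t)$, the analytic function
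$$F(t)=\prod_{a \in \A}\ \prod_{1 \leq i<j \leq q+1}\bigl(\phi_{1^j}'(t)^{Na}-\phi_{1^i}'(t)^{Na}\bigr)$$
vanishes at all the $\phi_u(0)$, and so on $\Lambda$. Suppose that one of its factors is identically zero, and choose $s$ with $a_s \neq 0$. Letting only $t_s$ vary, we see that $\phi_{s,1^j}'/\phi_{s,1^i}'=\phi_{s,1^{j-i}}' \circ \phi_{s,1^i}$ is constant, which contradicts lemma \ref{nonlinear}. So $F$ is a relation.
\end{proof}

\begin{lemm}
\label{conclusion}
Assume that $t_2(\omega)=c \cdot t_1(\omega)$ for all $\omega$. Then conditions (1) to (4) of theorem \ref{main theo}, and its last assertion, hold for $f=f_1$ and $g=f_2$.
\end{lemm}
\begin{proof}
We have $\phi_{2,u}(ct)=c\,\phi_{1,u}(t)$ for $t \in \Lambda_1$. Since $\Lambda_1$ has no isolated point, we can differentiate this identity on $\Lambda_1$, and we get $\mu_{f_1}=\mu_{f_2}$. In particular $\lambda_1=\lambda_2$. Let $\Psi=\Psi_1$ and $\Phi(t)=\Psi_2(ct)$. The graph of $\sigma$ is the image of $\Lambda_1$ under $(\Psi,\Phi)$, which gives (3). For $t \in \Lambda_1$, let $t'=\lambda_1\phi_{1,1}(t)$. By \eqref{deck}, we have $\Psi(t')=\Psi(t)$ and $\Phi(t')=\Phi(t)$. We also have $t' \neq t$, since $\phi_{1,1}(t) \neq \phi_{1,0}(t)$. As $\Lambda_1$ is uncountable, theorem \ref{theo poincare} applies and gives the rest.
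\end{proof}

\begin{proof}[Proof of theorems \ref{main theo} and \ref{theo independence}]
Theorem \ref{theo independence} follows from propositions \ref{relation} and \ref{linear} and lemma \ref{conclusion}.

For theorem \ref{main theo}, we take $f_1=f$ and $f_2=g$, in coordinates where neither disc $D$ contains $\infty$. By proposition \ref{linear} and lemma \ref{conclusion}, it suffices to show that each of the four conditions yields a relation. For (1) and (2), this is proposition \ref{relation}. If (3) holds, there is a word $u$ such that $\sigma$ agrees with an analytic function $G$ near $x_f(u0^\infty)$, and $\Psi_2(\phi_{2,u}(t_2))-G(\Psi_1(\phi_{1,u}(t_1)))$ is a relation. If (4) holds, and $Q=0$ is an equation of the curve, then $Q(\Psi_1(t_1),\Psi_2(t_2))$ is a relation.
\end{proof}

\begin{rema}
An arbitrary topological conjugacy between the Cantor sets of two horseshoes reduces to our situation. By uniform continuity, the first letter of the image of $\omega$ depends only on the first $n$ letters of $\omega$, for some $n$. The concatenations of the words $0^n0$ and $0^n1$ are therefore sent to the corresponding concatenations of two fixed words of length $n+1$. If the conjugacy preserves multipliers, theorem \ref{main theo} then applies to $f^{n+1}$ and $g^{n+1}$.
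\end{rema}

\begin{rema}
Theorem \ref{main theo} fails in characteristic $p$. If $|\theta|>1$ and $\epsilon \neq 0$ is small, the maps $\theta z+z^p$ and $\theta z+z^p+\epsilon z^{p^2}$ both have a horseshoe with $p$ branches on the disc $|z| \leq |\theta|^{1/(p-1)}$. All their finite cycles of period $n$ have multiplier $\theta^n$, but their degrees differ.
\end{rema}

\section{Norms of multipliers and fields of definition}
\label{sec fields}

In this section, we give two applications. The absolute values $|\mu_f(\omega)|$ only depend on the radii of the discs, so they cannot play the role that moduli play in Sullivan's theorem. The norm down to $\Qp$ does.

\begin{coro}
\label{norms}
Let $K=\Cp$ and let $L$ be a finite extension of $\Qp$. Let $f,g \in K(z)$ have horseshoes with the same number of branches, and with multipliers in $L$. If $N_{L/\Qp} \circ \mu_f=N_{L/\Qp} \circ \mu_g$, then there is $\tau \in \Gal(\Qpbar/\Qp)$ such that $\mu_g=\tau \circ \mu_f$, and the conclusions of theorem \ref{main theo} hold for $f^\tau$ and $g$.
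\end{coro}
\begin{proof}
Each $\tau$ extends to an isometric automorphism of $\Cp$. It carries the horseshoe of $f$ to a horseshoe of $f^\tau$ with spectrum $\tau \circ \mu_f$, and likewise for $g$. By theorem \ref{theo independence}, the distinct functions among the $\tau \circ \mu_f$ and the $\tau \circ \mu_g$ are algebraically independent. The two norms are monomials in these functions, so they are the same monomial, and $\mu_g$ occurs in the first one.
\end{proof}

We now turn to theorem \ref{theo subfield}. We use the notation of \S\ref{sec horseshoes} for a single horseshoe.

\begin{lemm}
\label{line}
If $\mu_f$ takes its values in a closed subfield $L$ of $K$, then $\Lambda \subset t_0L$ for any nonzero $t_0 \in \Lambda$.
\end{lemm}
\begin{proof}
We have $\lambda \in L$, and $\phi_u'(0) \in L$ for all $u$ by \eqref{limit}. Hence $\phi_1'(\phi_u(0))=\phi_{1u}'(0)/\phi_u'(0)$ belongs to $L$, and $\phi_1'(\Lambda) \subset L$ by density. By lemma \ref{nonlinear}, we can write $\phi_1'(t)=\phi_1'(0)+bt^e+\cdots$ with $b \neq 0$ and $e \geq 1$. For $t \in \Lambda$, we get
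$$bt^e=\lim_{n \to \infty}\lambda^{en}\bigl(\phi_1'(\lambda^{-n}t)-\phi_1'(0)\bigr) \in L,$$
so that $(t/t_0)^e \in L$. If $t$ is close to $t_0$, the binomial series shows that $t/t_0 \in L$. So there is a word $u$ with $\phi_u(\Lambda) \subset t_0L$. For every $t \in \Lambda$, the limit $\phi_u'(0)t$ of $\lambda^n(\phi_u(\lambda^{-n}t)-\phi_u(0))$ then belongs to $t_0L$, and so does $t$.
\end{proof}

The following lemma is essentially known (see \cite{Bez}), and we include its short proof. A point is \emph{postcritical} if it is a critical value of some iterate of $f$.

\begin{lemm}
\label{existence}
Let $f$ have degree at least $2$, and let $x$ be a repelling fixed point, with multiplier $\lambda$ and Poincaré function $\Psi$.
\begin{enumerate}
\item Every iterated preimage of $x$ is a value of $\Psi$, and $\Psi^{-1}(x) \neq \{0\}$.
\item The map $f$ has a repelling periodic point which is not postcritical.
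\item Assume that $x$ is not postcritical, and let $z_0=0,z_1,\dots,z_{m-1}$ be distinct points of $\Psi^{-1}(x)$, with $m \geq 2$. Then some iterate $f^n$ has a horseshoe whose set $\Lambda$ contains $cz_1,\dots,cz_{m-1}$ for some $c \in K^\times$.
\end{enumerate}
\end{lemm}
\begin{proof}
If $\Psi$ omits $y$, it omits $f^{-1}(y)$, so $y$ is a fixed point other than $x$, and it is not an iterated preimage of $x$. As $x$ is not critical, it has a preimage $\Psi(z) \neq x$, and then $\Psi(\lambda z)=x$. This proves (1).

Take $x=0$, let $z_1 \neq 0$ be a zero of $\Psi$, and let $e=e_\Psi(z_1)$. Near $z_1$, the functions $\Psi(z)-\Psi(\lambda^{-n}z)$ converge uniformly to $\Psi$, so for $n$ large they have zeros $w_n$ tending to $z_1$. Then $|\Psi(w_n)|$ is comparable to $|\lambda|^{-n}$, and $|\Psi'(w_n)|$ to $|\lambda|^{-n(e-1)/e}$. The point $\Psi(\lambda^{-n}w_n)$ is fixed by $f^n$, with multiplier $\lambda^n\Psi'(w_n)/\Psi'(\lambda^{-n}w_n)$, whose absolute value is comparable to $|\lambda|^{n/e}$. We obtain infinitely many repelling periodic points. This proves (2), since each critical orbit contains at most one cycle.

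If $x$ is not postcritical, the formula $\Psi(z)=f^n(\Psi(\lambda^{-n}z))$ shows that the $z_j$ are simple points of $\Psi$. For $r$ small, there are thus analytic injections $\gamma_j : \Delta_r \to K$ with disjoint images, such that $\gamma_j(0)=z_j$ and $\Psi \circ \gamma_j=\Psi$. For $n$ large, the discs $\Psi(\lambda^{-n}\gamma_j(\Delta_r)) \subset \Psi(\Delta_r)$ form a horseshoe for $f^n$. Up to a rescaling of the variable, its maps $\phi_j$ are the $\lambda^{-n}\gamma_j$, which gives (3).
\end{proof}

\begin{proof}[Proof of theorem \ref{theo subfield}]
The condition is sufficient, since repelling periodic points belong to the Julia set. Conversely, assume that all repelling multipliers belong to $L$. By lemma \ref{existence}, some iterate $f^N$ has a repelling fixed point $x$ which is not postcritical. Let $\Psi$ be its Poincaré function and let $\lambda \in L$ be its multiplier. By lemmas \ref{existence} and \ref{line}, the ratio of any two nonzero points of $\Psi^{-1}(x)$ belongs to $L$. After rescaling the variable, we thus have $\Psi^{-1}(x) \subset L$. If $f^{Nn}(y)=x$, then $\Psi^{-1}(y) \subset \lambda^{-n}\Psi^{-1}(x) \subset L$.

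Choose a coordinate on $\PP$ in which $x=0$ and $f^N(\infty)=0$. The zeros and poles of $\Psi$ belong to $L$, so $\Psi$ is a constant times a quotient of two Weierstrass products with coefficients in $L$. We rescale the coordinate so that this constant is $1$. Then $\Psi(L) \subset \PP(L)$, and by lemma \ref{existence} the backward orbit of $x$ under $f^N$ lies in $\PP(L)$.

By Hsia's theorem \cite{Hsia}, a family of meromorphic functions on a disc which omits two fixed values is equicontinuous. On a disc disjoint from the closed set $\PP(L)$, the iterates of $f^N$ omit $0$ and $\infty$. So the Julia set of $f^N$, which is that of $f$, is contained in $\PP(L)$. This set is infinite and $f$ maps it into itself, so $f \in L(z)$ by interpolation.
\end{proof}

\end{document}
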